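# Jucys–Murphy Elements and Matrix Integrals in High Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the class expansion of complete symmetric functions in Jucys–Murphy elements when the genus and the number of cycles are both proportional to the size of the permutation. For bounded cycle lengths we find an asymptotic equivalent, with an explicit constant, for the connected coefficients. The formula holds for every value of the Jack parameter, so it applies to polynomial integrals on the orthogonal group as well as the unitary group. The same theorem counts bipartite maps with prescribed face degrees. In particular, it gives the asymptotic number of maps on a non-orientable surface whose genus is proportional to the number of edges.

## 1. Introduction

### 1.1. Polynomial integrals on the unitary and orthogonal groups

Let $J_1,\dots,J_d$ be the Jucys–Murphy elements of $\mathbf S(d)$. Integration of polynomials over $\mathbf U(N)$ reduces to the identity

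$$\int_{\mathbf U(N)}\prod_{i=1}^d u_{ii}\,\overline{u_{i\pi(i)}}\,dU=N^{-d}\,[\pi]\prod_{i=1}^d(1+J_i/N)^{-1},\qquad N\ge d;$$

see [MN]. For $\mathbf O(N)$, permutations are replaced by perfect matchings [M, Z]. How large are the coefficients of the resulting series in $1/N$?

Both groups belong to a one-parameter family. Let $J^{(\alpha)}_\lambda$ be the Jack functions, and give the cell in row $i$ and column $j$ the content $c=\alpha(j-1)-(i-1)$. Put $p_j=\alpha jt_j$ and

$$\tau=\sum_\lambda\frac{J^{(\alpha)}_\lambda(p)}{\langle J^{(\alpha)}_\lambda,J^{(\alpha)}_\lambda\rangle_\alpha}\prod_{\Box\in\lambda}G_\varepsilon(c(\Box)),\qquad G_0(c)=\frac1{1-qc},\quad G_1(c)=(1+qc)^2 .$$

For $\mu=(\mu_1,\dots,\mu_n)$ of sum $d$, write $\partial_\mu=\partial_{t_{\mu_1}}\cdots\partial_{t_{\mu_n}}$. When $\alpha=1$, $\partial_\mu\tau|_{t=0}$ is the coefficient in $\prod_i G_\varepsilon(J_i)$ of a permutation with cycle lengths $\mu$. When $\alpha=2$ it is the orthogonal analogue. The *connected class coefficients* are

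$$C_h(\mu)=[q^{d+n-2+h}]\,\partial_\mu\log\tau\,\big|_{t=0},\qquad h=0,1,2,\dots$$

We call $h$ the Euler genus; for an orientable surface it is twice the genus.

For $\varepsilon=0$ these are the monotone Hurwitz numbers [GGN] and their Jack deformations [BCD]. Up to sign, they are the $1/N$ coefficients of the cumulants of the integrals above. For $\varepsilon=1$ and $\alpha=2$, $C_h(\mu)$ counts the colour-preserving gluings of labelled, vertex-bicoloured polygons with $2\mu_1,\dots,2\mu_n$ sides into a connected surface of Euler characteristic $2-h$. For $\alpha=1$ only oriented gluings are counted.

### 1.2. The class expansion problem in high genus

Matsumoto and Novak [MN] solved two extreme cases of the unitary problem: the top coefficients, given by Catalan numbers, and the coefficient of a full cycle, given by central factorial numbers. Fixed genus is treated in [GGN], and for maps in [BC]. Fixed $\mu$ and large genus are treated in [Y, ALR].

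Less is known when $h$ and $d$ grow together. For $\alpha=1$ and a single cycle, asymptotic equivalents appear in [ACCR, EFLW] for maps and in [BaL] for monotone Hurwitz numbers. For orientable maps with many faces, Budzinski and Louf [BL1, BL2] determined the count up to a factor $e^{o(d)}$, using recurrences from the KP and Toda hierarchies. To our knowledge, for $\alpha\ne1$ and many cycles even the exponential growth rate has not been determined.

### 1.3. Main results and organization

Section 2 states the main result, Theorem 2.2. It gives $C_h(\mu)$ up to a factor $1+o(1)$, for every $\alpha\geq1$ and both values of $\varepsilon$, when $\mu$ has bounded parts whose multiplicities are proportional to $h$. A symmetry then covers $0<\alpha<1$. Corollary 2.3 is the case of non-orientable maps.

Section 3 puts the recursion for $C_h(\mu)$ in a positive form and proves an upper bound. Section 4 compares the solution with a saddle point integral and completes the proof. No integrable hierarchy is used. The Appendix works out two examples.

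The form of the saddle point integral is the one-eigenvalue instanton of the physics literature [MSW, BEMN]; see [GM] for the non-orientable double scaling limit. Reading a Virasoro recursion as a random walk, and applying it to the smallest index, comes from work on intersection numbers [Ag, GNYZ, GYZ]. Checking a guessed equivalent with a random walk is also the method of [EFLW] for linear recurrences. Here the recursion is nonlinear, and we do not have an exact one-cycle formula on which to stop the walk.

## 2. Connected class coefficients

### 2.1. The recursion

Fix $\alpha\ge1$, and put $\rho=1/\alpha$, $s=1-\rho$ and $H_h(\mu)=\alpha^{1-n-h}C_h(\mu)$. We set $H_h(\mu)=0$ if $h<0$ or if an entry of $\mu$ is zero. The following is the coefficient form of the Virasoro constraints for $\log\tau$. See [BCD], and also [F] for $\varepsilon=0$ and [BN] for $\varepsilon=1$.

**Proposition 2.1** ([BCD]). *Let $p=\mu_1-\varepsilon$ and $K=\{2,\dots,n\}$. Then $H_0(1)=1$, and in all other cases*

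$$\begin{aligned}H_h(\mu)={}&2\varepsilon H_h(p,\mu_K)+\sum_{j\in K}\mu_jH_h(p+\mu_j,\mu_{K\setminus j})+s(\mu_1-1)H_{h-1}(p,\mu_K)\\&+\sum_{a+b=p}\Big(\rho H_{h-2}(a,b,\mu_K)+\sum_{\substack{h_1+h_2=h\\ I\sqcup I'=K}}H_{h_1}(a,\mu_I)H_{h_2}(b,\mu_{I'})\Big).\end{aligned}\tag{2.1}$$

The recursion holds for all $\alpha>0$. It shows that replacing $\alpha$ by $1/\alpha$ multiplies $H_h$ by $(-\alpha)^h$, so the assumption $\alpha\geq1$ loses nothing.

### 2.2. Explicit asymptotic formula

Fix a finite nonempty set $D$ of positive integers, with $D\ne\{1\}$ if $\varepsilon=1$. Define power series in $t=(t_j)_{j\in D}$, with nonnegative coefficients, by

$$\gamma_i=\sum_{j\in D,\ j\ge i}jt_j\binom{2j-2i}{j-i}R^{j-i},\qquad R=\begin{cases}(1-\gamma_0)^{-2},&\varepsilon=0,\\ 1+\gamma_0/2,&\varepsilon=1.\end{cases}\tag{2.2}$$

Let $\mathcal T$ be the interior of the set of $t\in(0,\infty)^D$ at which $R$ converges. Put

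$$M(x)=(4R)^\varepsilon\Big(1-\sum_{i\ge0}\gamma_{i+\varepsilon}(4R/x)^i\Big)=M_0-\sum_{i\ge1}M_ix^{-i},$$

$$z=\sqrt{1-x},\qquad U=\frac x{1-x},\qquad y=zx^{-\varepsilon}M(x),\qquad S(x)=\int_x^1y\,\frac{dx}x,\qquad\theta=x\frac d{dx}.$$

The inequality $M(1)>0$ says that the right side of the equation for $R$, a strictly convex function of $R$, has derivative less than $1$. Thus $M(1)>0$ on $\mathcal T$, and $M(1)\to0$ at boundary points of $\mathcal T$ in $(0,\infty)^D$.

For $t\in\mathcal T$, $M$ has a unique positive zero $x_*<1$, and all its zeros $x_i$ satisfy $|x_i|\le x_*$. With $z_i=\sqrt{1-x_i}$ (principal branch), define

$$\Theta(x)=\frac{M_0z^3x^{-\varepsilon}}{(1+z)^2}\prod_i\Big(\frac{z+z_i}{1+z}\Big)^2,\qquad A=S(x_*),\qquad B=\kappa\,\frac{U\Theta^{s}}{\sqrt{2\pi\,\theta y}}\bigg|_{x=x_*},$$

where

$$\kappa=\frac{\Gamma(1+\rho)}{2\pi\,4^\rho}\quad\text{if }\alpha>1,\qquad \kappa=\frac1{4\pi}\quad\text{if }\alpha=1.$$

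Let $\mathcal N=(0,\infty)^D$ if $\varepsilon=0$. If $\varepsilon=1$, let $\mathcal N$ be its subset where $\sum_j(j-1)\nu_j>1$; this says that the number of vertices of the map is proportional to $h$.

**Theorem 2.2.** *For each $\nu\in\mathcal N$ there is a unique $t\in\mathcal T$ with $-t_j\partial_{t_j}\log A=\nu_j$ for all $j\in D$. The Hessian $\Sigma$ of $-\log A$ in the variables $\log t_j$ is positive definite.*

*Let $h\to\infty$, through even values if $\alpha=1$. Let $\mu$ consist of $n_j$ parts equal to $j$, for $j\in D$, and let $n=\sum n_j$. Suppose that $\nu=(n_j/h)$ stays in a compact subset of $\mathcal N$. Then, uniformly, with $t=t(\nu)$,*

$$C_h(\mu)\sim\alpha^{n+h-1}\,\frac{B\;\Gamma(h-\frac32-\rho)}{A^{\,h-\frac32-\rho}\sqrt{(2\pi h)^{|D|}\det\Sigma}}\ \prod_{j\in D}\frac{n_j!}{t_j^{\,n_j}} .$$

We state one consequence before giving the proof. For $0<\zeta<1$, put

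$$E=\frac{\zeta(3-\zeta^2)}{(1-\zeta^2)(3+\zeta^2)},\qquad A=4(E-\operatorname{artanh}\zeta),\qquad\lambda=\frac{(1-\zeta^2)(3+\zeta^2)}{4(3-\zeta^2)^2}.$$

**Corollary 2.3.** *Let $n\to\infty$ with $h/n$ in a compact subset of $(0,1)$. Define $\zeta$ by $h/n=A/(4E)$, and put $\Sigma=d(4E/A)/d\log\lambda$. The number of rooted maps with $n$ edges on the non-orientable surface with $h$ cross-caps is asymptotic to*

$$\frac1{4\pi^{3/2}}\cdot\frac{1-\zeta}{1+\zeta}\cdot\frac{n\,2^h\,\Gamma(h-2)}{\sqrt{h\Sigma}\;\lambda^n A^{h-2}} .$$

The substitution is carried out in the Appendix.

*Conventions.* Estimates are uniform for $t$ in a compact subset of $\mathcal T$. The letters $C,c$ denote positive constants, and $\asymp$ means equality up to such constants. When $\alpha=1$, only even $h$ is considered.

## 3. A positive recursion

### 3.1. Summing the planar terms

Let $F_h=\sum_n\frac1{n!}\sum_\mu H_h(\mu)t_{\mu_1}\cdots t_{\mu_n}$. Setting $t_j=0$ for $j\notin D$ after differentiation, define

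$$W_{h,n}(x_1,\dots,x_n)=\sum_\mu\partial_\mu F_h\prod_i(x_i/4R)^{\mu_i}.$$

At first these are formal series in $t$. Write $f_+$ and $f_-$ for the parts of $f$ with positive and negative exponents of $x$. Write $f\equiv g$ if the coefficients of $x^p$ agree for all $p\ge1-\varepsilon$. Put $Y_i=[x^i]z^{-1}=4^{-i}\binom{2i}i$.

Let $P=(4R/x)^\varepsilon-2\varepsilon-\sum_j jt_j(4R/x)^j$. By (2.1), $W_{0,1}$ is determined by

$$PW_{0,1}-W_{0,1}^2\equiv(x/4R)^{1-\varepsilon}.$$

By (2.2), $x^{-\varepsilon}M=P/z-(P/z)_+$ and $P^2-y^2\equiv4(x/4R)^{1-\varepsilon}$. Hence

$$y=P-2W_{0,1}.\tag{3.1}$$

For every other $(h,n)$, the recursion takes the form $yW_{h,n}\equiv f$ in the first variable. Its unique solution is $zW_{h,n}=(x^\varepsilon f/M)_+$, where $1/M$ is expanded in powers of $1/x$.

Put $V_l=zx^{-l}$ and $W^{[l]}(x)=[x_2^l]\sqrt{1-x_2}\,W_{0,2}(x,x_2)$. The equation for $W^{[l]}$ is $yW^{[l]}\equiv-(\theta V_l)_-W_{0,1}$. Since $y\,\theta V_l\equiv0$, (3.1) gives

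$$2W^{[l]}=-(\theta V_l)_+,\qquad\text{equivalently}\qquad[x_1^ax_2^b]W_{0,2}=\frac{ab\,Y_aY_b}{2(a+b)} .\tag{3.2}$$

The series $\omega=W_{1,1}$ solves $y\omega\equiv s(\theta-1+\varepsilon)W_{0,1}$. Consequently $z\omega$ has nonnegative coefficients, and

$$[x^i]z\omega=\tfrac s4Y_i\,(1+O(1/i)).\tag{3.3}$$

Using (3.1) and $\theta M/M=\sum_i x_i/(x-x_i)$, summed over the zeros of $M$, we also find

$$2\omega=s\Big(\frac U2+1-\frac1z+\sum_i\frac{(1-z_i)(1-z)}{z(z+z_i)}\Big).\tag{3.4}$$

Call $X=h+n-2$ the *level*. For $X\ge1$, define symmetric functions $c_X$ of tuples of positive integers by

$$W_{h,n}=\sum_kc_X(k_1,\dots,k_n)\prod_i\frac{x_i^{k_i}}{\sqrt{1-x_i}},$$

with $c_X(k)=0$ if $n>X+2$. Throughout, $n$ is the length of $k$, $m$ is its sum, and $p=k_1-\varepsilon$.

By (3.2), the term joining the first index to the $j$th combines with the terms containing $W_{0,2}(x_1,x_j)$. Together they give multiplication by $-\theta V_{k_j}=(k_j+U/2)V_{k_j}$. Thus, for $X\ge2$,

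$$M_0c_X(k)=\sum_{i\ge1}M_ic_X(k_1+i,k_K)+(\mathcal Ac_{X-1})(k)+\mathcal Q_X(k),\tag{3.5}$$

where, with $\tilde Y_i=[x^i](2\omega/z)$ and $a,b\geq 1$,

$$\begin{aligned}(\mathcal Af)(k)={}&\sum_{j\in K}\Big(k_jf(p+k_j,k_{K\setminus j})+\frac12\sum_{a<p+k_j}f(a,k_{K\setminus j})\Big)+\rho\sum_{a+b\le p}f(a,b,k_K)\\&+\sum_{a\le p}\big(s(k_1-1)Y_{p-a}+\tilde Y_{p-a}\big)f(a,k_K),\\ \mathcal Q_X(k)={}&\sum_{a+b\le p}\ \sum_{\substack{X_1+X_2=X-1\\X_1,X_2\ge1}}\ \sum_{I\sqcup I'=K}c_{X_1}(a,k_I)\,c_{X_2}(b,k_{I'}).\end{aligned}$$

We call the three sums in $\mathcal A$ *joins*, *cuts* and *twists*. For $X=1$, the last two terms of (3.5) are replaced by

$$\begin{cases}1/8,&n=3,\\ [x^{p+k_2}](k_2+U/2)z\omega+s(k_1-1)[x^p]W^{[k_2]},&n=2,\\ [x^p]\big(\rho W_{0,2}(x,x)+s(k_1-1)\omega+\omega^2\big),&n=1.\end{cases}\tag{3.6}$$

**Lemma 3.1.** *Let $n\le X+2$ and $\sigma=(3X-n)/2$.*

1. *The series $(1-\gamma_\varepsilon)^X(4R)^mc_X(k)$ has nonnegative coefficients in $t$.*
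2. *For $t\in\mathcal T$, we have $0\le c_X(k)\le C(X)\,m^\sigma$.*
3. *If $N\to\infty$ and $k/N\to\ell\in(0,\infty)^n$, then $M(1)^XN^{-\sigma}c_X(k)$ tends to a limit $v_X(\ell)$ independent of $t$ and $\varepsilon$.*

*Parts 2 and 3 also hold for $t=0$, $\varepsilon=0$.*

*Proof.* Multiply (3.5) by $(4R)^{m-\varepsilon}$ and use the unknowns $(4R)^mc_X(k)$. Then $M_0$ becomes $1-\gamma_\varepsilon$, $M_i$ becomes $\gamma_{i+\varepsilon}$, and all other weights are nonnegative series. Part 1 follows by induction on $X$. In particular, the formal solution may be evaluated termwise.

By (3.2) and (3.3), the expressions (3.6) are $O(m^\sigma)$ and have scaling limits independent of $t$ and $\varepsilon$. By induction, the same holds for $M(1)^{X-1}(\mathcal Ac_{X-1}+\mathcal Q_X)$. Indeed, its sums are Riemann sums to which dominated convergence applies, since $Y_i\sim(\pi i)^{-1/2}$ and $\tilde Y_i/\sqrt i\to s/\sqrt\pi$. Finally, the coefficients of $1/M$ are nonnegative, decay exponentially, and sum to $1/M(1)$. ∎

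### 3.2. An upper bound

From now on $x=e^{-u}$, $x_*=e^{-u_*}$, and a prime denotes $d/du$. We always order $k$ so that $k_1$ is smallest. On $(0,u_*]$,

$$z\asymp u^{1/2},\quad U\asymp u^{-1},\quad S\asymp u^{3/2},\quad M\asymp u_*-u,\quad\omega=O(u^{-1}),\quad-(\log S)''\asymp u^{-2}.\tag{3.7}$$

For the last estimate, $S/u^{3/2}$ is analytic and nonzero at $0$. Elsewhere $S'=y$ is strictly log-concave and $y'(u_*)<0$, which gives $y'S<y^2$.

Put $e_u(k)=z^nx^{-m}$. After division by $z^{n-1}x^{\varepsilon-m}$, the joins, cuts and twists in $\mathcal Ae_u$ are at most, respectively,

$$w_-=m-k_1+(n-1)U/2,\qquad w_+=\rho(k_1-1),\qquad w_0=s(k_1-1)+2\omega .\tag{3.8}$$

Say that a Markov kernel on the positive integers *drifts down* if it changes $n$ by at most one, increases it with probability at most $C/n$, and decreases it with probability at least $c$ when $n\ge2$. For fixed $0<\vartheta<1$, one step $n\to n'$ satisfies $\mathbb E(n'!)^\vartheta\le(1-c')(n!)^\vartheta+C'$. After $i$ such steps, therefore,

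$$\mathbb E\,(n_i!)^\vartheta\le(1-c')^i(n_0!)^\vartheta+C.\tag{3.9}$$

**Proposition 3.2.** *For all $X\ge1$, all $k$, and all $u\in(0,u_*]$,*

$$c_X(k)\le CX^C\,X!\,\sqrt{n!}\ e_u(k)S(u)^{-X}.$$

*Proof.* Choose $C_1,C_2$ with $2\omega\le C_1+C_2y/S$. Put

$$\mathcal G_X(k)=\inf_{0<u\le u_*}e^{C_1u}e_u(k)S^{-X},\qquad f_X(n)=\sup_k\frac{c_X(k)}{X!\,\mathcal G_X(k)}.$$

The supremum is finite by Lemma 3.1. For $X\ge2$ and $n\leq X+2$, the infimum is attained at an interior point, where

$$w:=m+C_1+nU/2=Xy/S.$$

In particular, $M\ge c/X$ there. Estimate all terms of (3.5) using this one value of $u$. The result is

$$\frac{M_0c_X(k)}{X!\,\mathcal G_X(k)}\le(M_0-M)f_X(n)+M\Big(\frac{w_-f_{X-1}(n-1)+w_+f_{X-1}(n+1)+w_0f_{X-1}(n)}w+Cq_X(n)\Big),$$

where

$$q_X(n)=\frac1n\sum_{\substack{X_1+X_2=X-1\\n_1+n_2=n+1}}\binom{n-1}{n_1-1}\binom{X-1}{X_1}^{-1}f_{X_1}(n_1)f_{X_2}(n_2).$$

We have $w_-+w_++w_0\le w(1+C_2/X)$ and $w_+\le w/n$, and also $w_-\ge cw$ if $n\ge2$. Let $k$ approach the supremum, along a subsequence on which $w_\pm/w$ converge. We obtain

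$$f_X\le\Pi_Xf_{X-1}+(C_2/X)f_{X-1}+Cq_X,$$

where the kernel $\Pi_X$ drifts down.

Put $\beta_X=\max_nf_X(n)/\sqrt{n!}$. In $q_X$ we may assume $X_1\le X_2$. The conditions $n_i\le X_i+2$ imply $\binom{n-1}{n_1-1}\le n^2\binom{X-1}{X_1}$. So the terms with a given $X_1\ge2$ contribute at most

$$CX_1^{3/2}\binom{X-1}{X_1}^{-1/2}\beta_{X_1}\beta_{X_2}\le\frac CX\,2^{-X_1/4}\beta_{X_1}\beta_{X_2}$$

to $q_X(n)/\sqrt{n!}$. The last bound also holds for $X_1=1$, because then $\binom{n-1}{n_1-1}\le n^2$. By (3.9),

$$\beta_X\le C+C\sum_{Z=2}^X\frac1Z\Big(\beta_{Z-1}+\sum_{1\le j\le(Z-1)/2}2^{-j/4}\beta_j\beta_{Z-1-j}\Big).\tag{3.10}$$

Comparison with the analytic solution of $b(w)=Cw(1+b+b^2)/(1-w)$ shows that $\beta_X=O(\lambda^X)$ for some $\lambda\ge1$. Put $\lambda'=\max(1,2^{-1/8}\lambda)$, and use this bound for the factor $\beta_j$ in (3.10). Then $\tilde\beta_X=\max_{Z\le X}\beta_Z/\lambda'^Z$ satisfies

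$$\tilde\beta_X\le C+C\sum_{Z=2}^X\tilde\beta_{Z-1}/Z,$$

so it grows at most polynomially. If $\lambda'>1$, we may therefore replace $\lambda$ by $2^{-1/16}\lambda$ and repeat. After finitely many repetitions $\lambda'=1$. ∎

## 4. Comparison with a saddle point integral

Let $u=u(X,m)\in(0,u_*)$ solve $m=Xy/S$. Put $\Omega=U(\Theta/S)^s$, so that $\Omega\sim(3/2)^s/u$ as $u\to0$. For a small fixed $\delta>0$, define

$$\hat c_X(k)=\frac{\Gamma(X+s)}{2\pi i}\int_{u(1-i\delta)}^{u(1+i\delta)}e_v(k)\,\Omega(v)\,S(v)^{-X}\,dv .$$

**Theorem 4.1.** *As $X\to\infty$, we have $c_X(k)/\hat c_X(k)\to\kappa$, uniformly over all $k$ of length $n\le(\log X)^3$.*

### 4.1. Basic lemmas

Put $L_X=(\log X)^5$. A *state* is a pair $(X,k)$ with $X$ large and $n\le2L_X$. It is *active* if $n\le L_X$.

**Lemma 4.2.** *Uniformly over states,*

$$\hat c_X(k)=(1+o(1))\frac{\Gamma(X+s)\,e_u(k)\,\Omega\, S^{-X}}{\sqrt{2\pi X|(\log S)''|}}\asymp\frac{\Gamma(X+s)}{\sqrt X}\,e_u(k)S(u)^{-X}.$$

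*The upper bound remains true if $u$ is replaced by any $v\in(0,u_*]$.*

*Proof.* Substitute $v=u(1+w)$. The logarithms of $S(v)/S(u)$, $z(v)/z(u)$ and $\Omega(v)/\Omega(u)$ are uniformly bounded and holomorphic in a fixed disc about $w=0$. By (3.7), the saddle is uniformly nondegenerate. Since $n=o(\sqrt X)$, Laplace's method applies.

For the last assertion, $e^{mv}S(v)^{-X}$ is minimal at $u$ and $z$ is increasing, which settles $v\ge u$. For $v=ue^{-l}$ with $l>0$, (3.7) shows that $e_v(k)S(v)^{-X}$ is at least $\exp(cX\min(l,l^2)-nl/2)$ times its value at $u$. This factor is bounded below. ∎

Each linear term of (3.5) is a *transition* $(X,k)\to(X',k')$, whose weight is its coefficient divided by $M_0$. Call it *short* if $|m'-m|u\le X^{1/4}$, and *long* otherwise. Long transitions decrease both $X$ and $m$. Applying (3.8) at $u/2$ gives

$$\sum\text{weight}\cdot(S/X)^{X-X'}\,\frac{e_u(k')}{e_u(k)}\,e^{|m'-m|u/2}\le C.\tag{4.1}$$

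For a short transition, (3.7) and Lemma 4.2 give

$$\frac{u(X',m')}u=1+O\Big(\frac{1+|m'-m|u}X\Big),\qquad\frac{\hat c_{X'}(k')}{\hat c_X(k)}=(1+o(1))\,(S/X)^{X-X'}\frac{e_u(k')}{e_u(k)} .\tag{4.2}$$

Put $\mathcal E=(\log X)^C\big(X^{-1}e^{-k_1u/2}+X^{-2}\big)$, with $C$ sufficiently large.

**Lemma 4.3.** *At an active state,*

$$\sum_{\text{short}}\text{weight}\cdot\hat c_{X'}(k')=\Big(1+O\big(nX^{-1}e^{-k_1u/2}+X^{-2}\big)\Big)\,\hat c_X(k).$$

*The same holds with both subscripts of $\hat c$ decreased by one.*

*Proof.* Move all contours to that of $\hat c_X(k)$, and add the long transitions under the integral. By (4.1) and (4.2), the relative error is $O(e^{-cX^{1/4}})$.

On this contour, summing the series in $\mathcal A$ gives

$$\mathcal Ae_v=z^{n-1}x^{\varepsilon-m}\big(m-1+(n-1)U/2-\rho(U+\varepsilon)+2\omega+\eta\big),$$

$$\eta=\frac{x^p}{z^2}\Big(\rho-\frac12\sum_{j\in K}x^{k_j}\Big)-z\sum_{i\ge p}\big(s(k_1-1)Y_i+\tilde Y_i\big)x^i .$$

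Here $|\eta|\le C(k_1+n/u)e^{-k_1u}\le C(n/u)e^{-k_1u/2}$. Since $S/z\asymp u$, the term $\eta$ produces the stated error.

By (3.4), $(\log U\Theta^s)'=2\omega-1+s\varepsilon-\rho U$. The remaining part of the contribution of $\mathcal A$ is therefore

$$\frac{\Gamma(X-1+s)}{2\pi i}\int\big(z^{n-1}x^{\varepsilon-m}U\Theta^s\big)'\,S^{1-X-s}\,dv .$$

Integration by parts turns this into $\frac{\Gamma(X+s)}{2\pi i}\int Me_v\Omega S^{-X}dv$, with boundary terms of relative size $O(e^{-cX})$. The first sum in (3.5) contributes the same integral with $M_0-M$ in place of $M$. The proof with decreased subscripts is identical. ∎

Define a Markov kernel $\mathsf P$ by giving each short transition a probability proportional to $\text{weight}\cdot\hat c_{X'}(k')$. Put

$$r=\frac{c_X(k)}{\hat c_X(k)},\qquad\psi=1+(n!)^{3/4}e^{-(\log X)^4}.$$

If $n\le(\log X)^3$, then $\psi\le2$. At inactive states, Proposition 3.2 gives

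$$1+r\le X^{-3}\psi.\tag{4.3}$$

**Lemma 4.4.** *Suppose $\Lambda\ge1$ and $r\le\Lambda\psi$ at all states with level in $[X/2,X]$. Then $|r-\mathsf Pr|\le\Lambda\mathcal E\psi$ at active states of level $X$.*

*Proof.* Divide (3.5) by $M_0\hat c_X(k)$. The short transitions are handled by Lemma 4.3, since $\mathsf P\psi\le Cn\psi$. The long ones contribute $O(X^{-2})$ by Proposition 3.2 and (4.1). It remains to bound $\mathcal Q_X$, where we may assume $X_1\le X_2$.

If $X_1>L_X$, apply Proposition 3.2 to both factors. We have $X_1!X_2!/X!\le e^{-c(\log X)^6}$, which outweighs $X^C2^n\sqrt{n!}$. These terms contribute $O(X^{-2})$.

If $X_1\le L_X$, bound the first factor by Proposition 3.2 at $u/2$. Bound the second by the hypothesis and Lemma 4.2 at $u$. The sum over $a,b$ is controlled by

$$\sum_{a+b\le p}e^{-au/2}x^{p-a-b}=O(u^{-2}),$$

which cancels the extra factor $zS\asymp u^2$. Since $|I|\le X_1+1$, there are at most $n^{X_1+1}$ choices of $I$. The relative contribution is thus at most $\Lambda\psi\,((\log X)^C/X)^{X_1+1}$. Sum over $X_1\ge1$. ∎

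### 4.2. Convergence of the ratio

Start the chain $\mathsf P$ at an active state of level $X>X_0$, where $X_0$ is large. Stop it when it reaches level $X_0$ or an inactive state. Write $\psi_0$ for the initial value of $\psi$. A subscript $Z$ denotes the value on entering level $Z$, taken to be zero if that level is not reached.

**Lemma 4.5.** *The length $n$ drifts down from each level to the next. The expected number of steps is finite, and*

$$\mathbb E\,\psi_Z^{6/5}\le C\psi_0^{6/5},\qquad\mathbb E\sum_{\text{steps}}\mathcal E\psi\le X_0^{-1/20}\psi_0 .$$

*If $\alpha>1$, a step leaving a level with $n=1$ keeps $n=1$ with conditional probability at least $c$.*

*Proof.* By (3.7), either $u\ge u_*/2$ or $mu\ge cX$. Hence $n/u\le Cm$.

Use the normalization of (3.8). The total weight of $\mathcal A$ is at most $Cm$, and the cuts have weight at most $m/n$. If $n\ge2$, the short joins have weight at least $m/2$. If $n=1$, the terms with $m-m'\le\varepsilon+1/u$ give the twists weight at least $cs(m-1)$, and the cuts weight at least $c(m-2)$. By (4.2), this proves both assertions about $n$. The bound on $\psi_Z$ follows from (3.9) with $\vartheta=9/10$.

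The same estimates show that, for $m\ge3$, a step leaves the current level $Z$ with probability at least $c\min(1,m/Z)$. Every other step increases $m$. So the expected number of steps at level $Z$ is at most $C\sqrt Z$.

Next let $\Phi=\sum_ie^{-k_iu/2}$. We claim that, at level $Z$,

$$\mathsf P\Phi\le\Phi-ce^{-k_1u/2}+Cn/Z.\tag{4.4}$$

By (4.1) and (4.2), the change in $u$ costs $O(n/Z)$, so we may keep $u$ fixed. Every step removes the term $e^{-k_1u/2}$. A step within the level replaces it by a term whose mean is

$$(1+o(1))\,e^{-k_1u/2}\sum_{i\ge1}M_ie^{iu/2}/M_0\le(1-c)\,e^{-k_1u/2},$$

because $M$ is positive at $u_*/2$. For the new entries created by $\mathcal A$, the weighted sum of the terms $e^{-au/2}$ is $O(1/u)$ for the joins with each $j$, for the cuts, and for the twists. For example, the cuts give at most $2z^2\sum_{a+b\le p}x^{p-a-b}e^{-au/2}=O(1/u)$. Converting weights to probabilities multiplies by $O(u/Z)$. This proves (4.4).

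Sum (4.4) over the steps of one level, using $e^{-k_1u/2}\ge\Phi/n$ at the first step. We obtain

$$\mathbb E\,\Phi_{Z-1}\le(1-c/L_Z)\,\mathbb E\,\Phi_Z+CL_Z/\sqrt Z .$$

Hence $\mathbb E\,\Phi_Z\le2Z^{-1/3}$ for $Z\le X-(\log X)^7$.

The same summation shows that, given the entering state, the expected sum of $\mathcal E$ over level $Z$ is at most $(\log Z)^C(\Phi_Z/Z+Z^{-3/2})$. The function $\psi$ is constant during a level, and Hölder's inequality gives

$$\mathbb E\,\psi_Z\Phi_Z\le C\psi_0L_Z(\mathbb E\,\Phi_Z)^{1/6}.$$

Thus level $Z$ contributes at most $\psi_0(\log Z)^CZ^{-19/18}$. The exceptions are the top $(\log X)^7$ levels, which together contribute at most $\psi_0(\log X)^C/X$. Summing over $Z>X_0$ finishes the proof. ∎

**Proposition 4.6.** *The convergence in Theorem 4.1 holds with some finite constant $\kappa'$ in place of $\kappa$.*

*Proof.* Let $\Lambda$ be one plus the supremum of $r/\psi$ over states with level in $[X_0/2,X]$. It is finite by Lemmas 3.1 and 4.2. Optional stopping, Lemmas 4.4 and 4.5, and (4.3) give

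$$r(X,k)=\mathbb E[\,r\,;\ \text{the chain stops at level }X_0]+O(\Lambda X_0^{-1/20}\psi_0).\tag{4.5}$$

The probability of stopping earlier is $O(X_0^{-2}\psi_0)$. For one sufficiently large $X_0$, (4.3) and (4.5) give $\Lambda\le C(X_0)+\Lambda/2$. So $\Lambda$ is bounded independently of $X$.

Let $r^+$ and $r^-$ be the upper and lower limits of $r$ as $X\to\infty$ with $n\le(\log X)^3$. They are finite. By Lemma 3.1 and the substitution $v\mapsto v/m$ in $\hat c$, the one-entry limit

$$r_{X_0}=\lim_{m\to\infty}r(X_0,(m))$$

exists and is independent of $t$. Fix $X_0$, odd if $\alpha=1$, and let $X\to\infty$. We make two observations about the final state.

First, it has level $X_0$ and $n=1$ with probability at least some $c>0$ independent of $X_0$. Indeed, by (3.9) there is a constant $n_*$ such that, with probability at least $1/2$, the chain enters level $X_0+n_*$ with $n\le n_*$. At each remaining level, $n$ decreases with probability bounded below if $n\ge2$. For $\alpha>1$, it remains $1$ with probability bounded below once it equals $1$. For $\alpha=1$, it can instead alternate between $1$ and $2$, and parity forces the final value $1$.

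Second, the final value of $m$ is large. The function $g=\hat c_{X-1}/\hat c_X\asymp S/X$ satisfies $\mathsf Pg\le(1+C\mathcal E)g$, by Lemma 4.3. Hence $g\exp(-C\sum\mathcal E)$, with the sum taken over the preceding steps, is a supermartingale. Its initial value is $O(1/X)$. On states of level $X_0$ with $m\le m_0$, $g$ is bounded below by a constant depending on $X_0$ and $m_0$. For each fixed $m_0$, the probability of ending at such a state is therefore at most

$$\mathbb P\Big(\sum\mathcal E>1\Big)+o(1)\le2X_0^{-1/20}+o(1).$$

Finally, by (3.9) and the bound on $\mathbb E\,\psi_{X_0}^{6/5}$, states with $n>(\log X_0)^3$ make a vanishing contribution to (4.5) as $X_0\to\infty$. We conclude that

$$r^+\le c\,r_{X_0}+(1-c)r^++o(1),\qquad r^-\ge c\,r_{X_0}+(1-c)r^--o(1).$$

Thus $r^+\le\liminf r_{X_0}\le\limsup r_{X_0}\le r^-$. ∎

### 4.3. The constant

*Proof of Theorem 4.1.* We must show that $\kappa'=\kappa$. Recall that $\sigma=(3X-n)/2$, and write $|\ell|=\sum\ell_i$. Let $m\to\infty$ in Proposition 4.6 and use Stirling's formula. Uniformly for $n\le(\log X)^3$,

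$$v_X(\ell)=(\kappa'+o(1))\,\Gamma(X+s)\,(3/2)^{X+s}\,\frac{|\ell|^\sigma}{\Gamma(\sigma+1)} .\tag{4.6}$$

For all $n\leq X+2$, Proposition 3.2 gives the same expression as an upper bound, with $X^C\sqrt{n!}$ in place of $\kappa'+o(1)$.

One average of the functions $v_X$ can be computed exactly. Take $t=0$ and $\varepsilon=0$, and put

$$\mathcal F_X=\sum_{\substack{h+n-2=X\\ n\geq1}}\frac{\rho^{n-1}}{n!}\sum_\mu H_h(\mu)\prod_i\frac{(x/4)^{\mu_i}}{\mu_i},\qquad\mathcal W=\sum_{X\ge-1}\hbar^{X+1}\theta\mathcal F_X .$$

Sum (2.1) with weight $\hbar^{h+n-1}\rho^{n-1}(x/4)^d/\big((n-1)!\prod_{j\ge2}\mu_j\big)$. The joins, twists and cuts multiply a term of $\hbar\mathcal W$ by $\rho(\mu_1-1)$, $s(\mu_1-1)$ and $d-\mu_1$, respectively. Hence

$$\mathcal W=x/4+\mathcal W^2+\hbar(\theta-1)\mathcal W .$$

This equation does not involve $\alpha$; for $\alpha=1$ it is the quantum curve of [DDM].

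The coefficients of $\mathcal W$ are Laurent polynomials in $z$. The series $\mathcal P$ formed from the most singular terms of the coefficients of $\mathcal W-\frac12$ solves $\mathcal P^2-\hbar\mathcal P'=u/4$, the Riccati form of the Airy equation. So, for $X\ge1$ and $u\to0$,

$$\mathcal F_X\sim\lambda_X\big(\tfrac23u^{3/2}\big)^{-X},\qquad\sum_{X\ge1}\lambda_Xw^X=\log\sum_{j\ge0}\frac{\Gamma(j+\frac16)\Gamma(j+\frac56)}{2\pi\,j!}\,w^j .$$

Taking the logarithm preserves the asymptotics of these factorially growing coefficients [Be]. Thus $\lambda_X\sim\Gamma(X)/2\pi$.

On the other hand, Lemma 3.1 and dominated convergence give

$$(3/2)^X\lambda_X=\sum_{n=1}^{X+2}\frac{\rho^{n-1}}{n!}\int_{(0,\infty)^n}v_X(\ell)\prod_i\chi(\ell_i)\,d\ell,\qquad\chi(l)=\int_1^\infty\frac{e^{-lw}}{\sqrt w}\,dw .\tag{4.7}$$

Put $\xi(v)=\log\frac{1+\sqrt v}{1-\sqrt v}$. Then $\int_0^\infty e^{vl}\chi(l)\,dl=\xi(v)/\sqrt v$, so Laplace inversion gives

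$$\int\frac{|\ell|^\sigma}{\Gamma(\sigma+1)}\prod_i\chi(\ell_i)\,d\ell=\frac1{2\pi i}\int_{\operatorname{Re}v=1-1/X}v^{-3X/2-1}\xi(v)^n\,dv .$$

The right side is $O((2\log X)^n)$. Terms with $n>(\log X)^3$ are therefore negligible, even with the factor $X^C\sqrt{n!}$. The other terms are nonnegative, so (4.6) can be inserted in (4.7). For $\alpha>1$, Hankel's formula at $v=1$ gives

$$\frac1{2\pi i}\int v^{-3X/2-1}e^{\rho\xi(v)}\,dv\sim\frac{4^\rho(3X/2)^{\rho-1}}{\Gamma(\rho)} .$$

Consequently $1/2\pi=\kappa'4^\rho/\Gamma(1+\rho)$, as required.

For $\alpha=1$, only $n\equiv X\pmod2$ occurs, so $e^\xi$ is replaced by $(e^\xi\pm e^{-\xi})/2$. The function $e^{-\xi}$ is holomorphic in the right half-plane and contributes zero. This doubles $\kappa'$. ∎

### 4.4. Proof of Theorem 2.2

Fix $j\in D$ and put $V=(4R)^j\sum_{l=1}^jY_{j-l}V_l$. Its negative part is $(4R/x)^j$. By (3.1) and (3.2), $\partial_{t_j}y=\theta V$ at fixed $x/R$. Since $y$ vanishes at both ends of the integral defining $A$, we obtain $\partial_{t_j}A=-V(x_*)$.

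We also have $\partial_{t_j}F_h=(4R)^j\sum_{l=1}^jY_{j-l}c_{h-1}(l)$. For fixed $m$, $u_*-u(X,m)=O(1/X)$. Theorem 4.1 and Lemma 4.2 therefore give, locally uniformly on $\mathcal T$,

$$t_j\partial_{t_j}F_h\sim(-t_j\partial_{t_j}\log A)\;B\;\Gamma(h-\tfrac12-\rho)\,A^{-(h-\frac32-\rho)} .\tag{4.8}$$

Let $\varphi=-\log A$, regarded as a function of $b=\log t$ on the convex set $\log\mathcal T$. By Lemma 3.1, the left side of (4.8) is $(1-\gamma_\varepsilon)^{1-h}$ times a series with nonnegative coefficients. Hence $\varphi+\log(1-\gamma_\varepsilon)$ is a limit of convex functions. The series $(1-\gamma_\varepsilon)^{-1}$ has positive coefficients at $1$ and at every $t_j$, so its logarithm has positive definite Hessian in $b$. It follows that $\Sigma$ is positive definite.

Next, $\varphi-\nu\cdot b$ attains its minimum for every $\nu\in\mathcal N$. At finite boundary points $M(1)\to0$, so $A\to0$ and $\varphi\to\infty$. To control $b\to\infty$, note that all $b_j$ are negative, and use $M(x_*)=0$.

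- If $\varepsilon=0$, then $A\le u_*\le|b_j|$, and $-\nu\cdot b$ dominates.
- If $\varepsilon=1$, then $A\le4R/x_*$ and $t_j(4R/x_*)^{j-1}\le1$. Thus $b_j\le(j-1)\varphi$, and $\varphi-\nu\cdot b\ge\big(1-1/\sum_j(j-1)\nu_j\big)|\nu\cdot b|$.

So $t(\nu)$ exists and is unique. It is continuous by the inverse function theorem.

Finally, take $t=t(\nu)$ with $\nu_j=n_j/h$. The terms of the series $t_j\partial_{t_j}F_h$, divided by their sum, define the law of a random exponent vector $\mathbf N$. Apply (4.8) at the points $te^{w/\sqrt h}$, for real vectors $w$. It shows that $(\mathbf N-h\nu)/\sqrt h$ is asymptotically a centred Gaussian vector with covariance $\Sigma$. The factor $(1-\gamma_\varepsilon)^{1-h}$ gives

$$|\mathbb E\,e^{iw\cdot\mathbf N}|\le e^{-ch|w|^2},\qquad w\in[-\pi,\pi]^D.$$

Fourier inversion and dominated convergence now yield

$$\mathbb P(\mathbf N=h\nu)\sim\big((2\pi h)^{|D|}\det\Sigma\big)^{-1/2}.$$

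The coefficient of $\prod_it_i^{n_i}$ in $t_j\partial_{t_j}F_h$ is $n_jH_h(\mu)/\prod_in_i!$. Together with (4.8), this proves the theorem. ∎

## Appendix: Examples

In both examples $M$ has a single zero, and we write $x_*=1-\zeta^2$.

### A.1. The identity class

Take $\varepsilon=0$ and $\mu=(1^d)$. Then $M_0=2/(3-\zeta^2)$, and

$$t=\frac{2(1-\zeta^2)}{(3-\zeta^2)^3},\qquad A=2\operatorname{artanh}\zeta-\frac{6\zeta}{3-\zeta^2},\qquad\frac hd=\frac{(3-\zeta^2)\operatorname{artanh}\zeta}\zeta-3,$$

$$B=\frac{\kappa\,(1-\zeta^2)}{\zeta^2\sqrt{2\pi M_0\zeta}}\Big(\frac{4M_0\zeta^5}{(1+\zeta)^4}\Big)^{1-\rho}.$$

### A.2. Proof of Corollary 2.3

Take $\varepsilon=1$ and $D=\{2\}$. Then $R=2(3-\zeta^2)/(3+\zeta^2)$, $M_0=16/(3+\zeta^2)$ and $2t=\lambda$. Integration gives the stated value of $A$, and $-t\,\partial_tA=tV(x_*)=4E$. For $\alpha=2$,

$$B=\frac1{4\sqrt2\,\pi}\cdot\frac{1-\zeta}{1+\zeta}.$$

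By Tutte's bijection, rooted maps with $n$ edges correspond to rooted bipartite quadrangulations with $n$ faces on the same surface. In Euler genus $h$, their number is

$$\frac{2\alpha n}{(2\alpha)^n\,n!}\,C_h(2^n).$$

Here $\alpha=2$ counts maps on all surfaces, and $\alpha=1$ counts the orientable ones. By Theorem 2.2, the orientable maps form a proportion $2^{-h}h^{O(1)}$ of the total when $h$ is even, and there are none when $h$ is odd. The corollary follows. ∎
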